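\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,latexsym}
\usepackage{charter,eucal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\PG{\mathbf{PG}}
\def\AG{\mathbf{AG}}
\def\eop{\hspace*{\fill}$\blacksquare$}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\hT}{\mathbf{T}}

\title[Translation quadrangles of order $p^2$]{Generalized ovals, planar functions and translation quadrangles of order $p^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that, for every prime $p$, the parabolic quadrangle $\mQ(4,p^2)$ is the only translation generalized quadrangle of order $p^2$. For odd $p$, this says that every generalized oval of $\PG(5,p)$ is a generalized conic, which extends Segre's theorem from points to lines. The proof passes through a second classification: every planar function on $\F_{p^2}$ is equivalent to $x^2$, so that the Dembowski-Ostrom conjecture holds for all fields of prime square order. As an application, in any translation quadrangle of order $(p^2,p^4)$, $p$ odd, the subquadrangles of order $p^2$ through the translation point are classical, and their subtended ovoids through that point are elliptic quadrics or Kantor-Knuth ovoids.
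\end{abstract}

\setcounter{tocdepth}{1}
{\footnotesize
\tableofcontents
}

\section{Introduction}

\subsection{Classical subquadrangles}

In \cite{TT}, J. A. Thas and K. Thas solve a decomposition problem for covers attached to a generalized quadrangle $\mS$ of order $(s,s^2)$ with a doubly subtended subquadrangle $\mS'$ of order $s$. They assume that $\mS'$ contains a whole line of translation points of $\mS$. Their main proof opens by deducing from this that $\mS' \cong \mQ(4,s)$, and all their work on subtended ovoids takes place inside that quadric.

If only one translation point is available, one merely knows that $\mS'$ is again a translation generalized quadrangle (TGQ). One then runs into a basic open problem of the theory \cite{PT,TGQ}.

\begin{quote}
{\em Is every TGQ of odd order $s$ isomorphic to $\mQ(4,s)$?}
\end{quote}

In projective terms, the question is whether every generalized oval of $\PG(3n-1,q)$, $q$ odd, is a generalized conic. These objects were introduced in 1971 \cite{T71}. For $n = 1$ the answer is given by Segre's theorem \cite{Segre}, which settles TGQs of prime order. For $n > 1$ there are characterizations under extra hypotheses: one of the projection spreads is regular \cite{CTW}, or triples of elements are in perspective \cite{T11}. As far as we know, no unconditional result was available for any $n > 1$ beyond a few small orders. Even the case of lines on an elliptic quadric $\mQ(5,q)$, raised by Shult and Thas \cite{ST}, was left open; see \cite{BMS}.

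Our main result settles all prime square orders.

\begin{theorem}
\label{MT1}
Let $p$ be a prime. Every TGQ of order $p^2$ is isomorphic to $\mQ(4,p^2)$. For $p$ odd, every generalized oval of $\PG(5,p)$ is a generalized conic.
\end{theorem}

In section \ref{sub} we return to the situation of \cite{TT}, and recognize the subquadrangle from a single translation point when $s = p^2$.

\subsection{Planar functions}

A map $f$ from a field of odd order to itself is {\em planar} if $z \mapsto f(z + \delta) - f(z)$ is a bijection for each $\delta \ne 0$. Planar functions describe a class of projective planes studied by Dembowski and Ostrom \cite{DO}. The conjecture named after them predicts that a planar function has degree $2$ as a polynomial map over the prime field. It fails in characteristic $3$ \cite{CM}, and we know of no counterexample in larger characteristic.

For fields of prime order, the conjecture was proved independently by Gluck \cite{Gluck}, Hiramine \cite{Hir}, and R\'onyai and Sz\H{o}nyi \cite{RS}. For fields of order $p^2$, Coulter \cite{Coulter} proved it for monomials. We remove that restriction.

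\begin{theorem}
\label{MT2}
Let $p$ be an odd prime. Every planar function on $\F_{p^2}$ is equivalent to $z \mapsto z^2$. In particular, it is quadratic, and its projective plane is Desarguesian.
\end{theorem}

The link between the two theorems is not special to order $p^2$. The union of the elements of a generalized oval can be cut into parallel slices, each of which is the graph of a function $f_x$ (see section \ref{slice}).

\begin{theorem}
\label{MT3}
Let $\mO$ be a generalized oval of $\PG(3n-1,p)$, with $p$ an odd prime.
\begin{itemize}
\item[{\rm (i)}] Every slice function $f_x$ of $\mO$ is planar.
\item[{\rm (ii)}] If $p > n$ and all $f_x$ are quadratic, then $\mO$ is a generalized conic.
\end{itemize}
\end{theorem}

So for $p > n$, a nonclassical TGQ of order $p^n$ would refute the Dembowski-Ostrom conjecture for $\F_{p^n}$.

Several ideas are borrowed. The proof of Theorem \ref{MT2} follows the plan of Gluck \cite{Gluck}, in which character sums produce an arc, and Segre's theorem produces a conic. Sums of a bent function over half-dimensional subspaces are a standard tool \cite{CMP}, as is the integrality of its value distribution \cite{KP}. Part (i) of Theorem \ref{MT3} is a Fourier form of a parity theorem of Bagchi, Brouwer and Wilbrink \cite{BBW}. The new point is that in two variables, a negative sign in the character sums forces the graph to be a cap, and that half of the components of a planar function have this sign.

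\subsection{Organization}

Section \ref{basic} fixes the geometric terminology and states the results that we quote. Section \ref{sums} collects some facts on character sums. Theorem \ref{MT2} is proved in section \ref{planar}. Sections \ref{slice} and \ref{quad} contain the two parts of Theorem \ref{MT3}, and the proof of Theorem \ref{MT1}. Section \ref{sub} gives applications to subquadrangles, subtended ovoids and related structures. In the last section we indicate what remains open.

\section{Basic geometric notions}
\label{basic}

All geometries are finite. General references are \cite{PT,TGQ}.

\subsection{Quadrangles}

A {\em generalized quadrangle} of {\em order $(s,t)$}, with $s, t > 1$, is a point-line geometry with $s + 1$ points on each line and $t + 1$ lines on each point, in which two points are on at most one line, and in which a point not on a line $L$ is collinear with exactly one point of $L$. If $s = t$, we say that it has {\em order $s$}.

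An {\em ovoid} is a set of points meeting each line once. Suppose that $\mS$ has order $(s,s^2)$, and that $\mS'$ is a subquadrangle of order $s$. For a point $e$ outside $\mS'$, the points of $\mS'$ collinear with $e$ form an ovoid $\mO_e$ of $\mS'$, the ovoid {\em subtended} by $e$.

\subsection{Translation quadrangles}

A {\em symmetry} about a line $L$ is an automorphism fixing every line that meets $L$. The line is an {\em axis of symmetry} if there are $s$ such automorphisms. A point $\infty$ is a {\em translation point} if all lines through it are axes of symmetry, and the quadrangle is then a TGQ. The symmetries about these lines generate an abelian group, which acts regularly on the points not collinear with $\infty$ \cite[Chapter 8]{PT}.

\subsection{Generalized ovals}

Let $V$ be a vector space of dimension $3n$ over $\F_p$, and put $q = p^n$. A {\em generalized oval} (or pseudo-oval) of $\PG(3n-1,p)$ is a set $\mO$ of $q + 1$ subspaces $E_c$ of $V$, each of dimension $n$, such that:
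\begin{itemize}
\item[(a)] any three of them span $V$;
\item[(b)] each $E_c$ lies in a subspace $T_c$ of dimension $2n$, its {\em tangent space}, which meets every other element trivially.
\end{itemize}
Condition (b) in fact follows from (a) \cite{T71}.

The points of a nonsingular conic of $\PG(2,q)$, viewed as $\F_p$-subspaces of $\F_q^3$, form a generalized oval. Its images under $\F_p$-linear bijections are the {\em generalized conics}.

\begin{theorem}[{\cite[\S 8.7 and 3.2.2]{PT}}]
\label{rep}
Let $\mS$ be a TGQ of order $s$. Then $s = p^n$ for a prime $p$, and $\mS$ is isomorphic to the quadrangle $\hT(\mO)$ of some generalized oval $\mO$ of $\PG(3n-1,p)$. If $\mO$ is a generalized conic, then $\hT(\mO) \cong \mQ(4,s)$.
\end{theorem}

\subsection{Caps and translation ovoids}

We use Segre's theorem through its well-known extension to three dimensions.

\begin{theorem}[Barlotti \cite{Bar}, Panella \cite{Pan}]
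\label{BP}
For $q$ odd, a set of $q^2 + 1$ points of $\PG(3,q)$, no three of which are collinear, is an elliptic quadric.
\end{theorem}

An ovoid of $\mQ(4,q)$ is a {\em translation ovoid} if, for one of its points, some group of automorphisms fixing that point linewise acts regularly on its other points. For $q$ odd, translation ovoids correspond to semifield flocks of the quadratic cone. Elliptic quadrics correspond to linear flocks, and Kantor-Knuth ovoids to Kantor-Knuth flocks \cite{BTVM,Lun}. A semifield flock of $\PG(3,r^n)$ which is linear over $\F_r$ is of one of these two types when $r \geq 4n^2 - 8n + 2$ \cite{BBL}. For $n = 2$ this bound is no restriction, which gives the following.

\begin{theorem}
\label{trov}
For $p$ an odd prime, every translation ovoid of $\mQ(4,p^2)$ is an elliptic quadric or a Kantor-Knuth ovoid.
\end{theorem}

\subsection{Planar functions}

From now on, $p$ is an odd prime unless stated otherwise. Let $Z$ and $Y$ be $\F_p$-spaces of the same dimension $n$. A map $f: Z \to Y$ is {\em planar} if $z \mapsto f(z + \delta) - f(z)$ is bijective for all $\delta \ne 0$. Its {\em components} are the functions $\xi f: Z \to \F_p$, with $\xi$ a nonzero element of the dual space $Y^*$. Two maps are {\em equivalent} if one arises from the other by linear bijections of domain and codomain, and addition of an affine map.

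We call $f$ {\em quadratic} if it has the form
\begin{equation}
\label{qf}
f(z) = \tfrac12 \beta(z,z) + (\text{an affine map}),
\end{equation}
with $\beta: Z \times Z \to Y$ symmetric and bilinear. Such a map is planar if and only if $\beta(\delta,\cdot)$ is bijective for all $\delta \ne 0$, that is, if and only if $\xi\beta$ is nondegenerate for all $\xi \ne 0$.

The affine plane of a planar function has point set $Z \times Y$. Its lines are the cosets of $\{0\} \times Y$ and the translates of the graph of $f$. Equivalent functions give isomorphic planes, and the function $z^2$ on $\F_q$ gives $\AG(2,q)$ \cite{DO,CM}.

\section{Synopsis of character sums}
\label{sums}

Put $\omega = e^{2\pi i/p}$. All congruences below are taken in $\Z[\omega]$; note that $2\Z[\omega] \cap \Z = 2\Z$.

\begin{lemma}
\label{cyc}
\begin{itemize}
\item[{\rm (a)}] If $\sum_{j=0}^{p-1} a_j\omega^j = 0$ with integers $a_j$, then all $a_j$ are equal. In particular, $p$ divides $\sum_j a_j$.
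\item[{\rm (b)}] If $\alpha \in \Z[\omega]$ and $\alpha\overline{\alpha} = p^2$, then $\alpha = \pm p\,\omega^j$ for a unique sign and a unique $j \in \F_p$.
\item[{\rm (c)}] If $\omega^j \equiv 1 \pmod 2$, then $\omega^j = 1$.
\end{itemize}
\end{lemma}

{\em Proof}.\quad
Part (a) holds because $1 + T + \cdots + T^{p-1}$ is the minimal polynomial of $\omega$.

For (b), compare \cite{KSW}. There is only one prime ideal of $\Z[\omega]$ above $p$, so $\alpha$ and $\overline{\alpha}$ generate the same ideal, namely $p\Z[\omega]$. Hence $\alpha/p$ is an algebraic integer. The Galois group is abelian, so all conjugates of $\alpha/p$ have absolute value $1$. By Kronecker's theorem, $\alpha/p$ is a root of unity of $\mathbb{Q}(\omega)$, and these are the $2p$ distinct numbers $\pm\omega^j$.

For (c), if $\omega^j \ne 1$, then $1 - \omega^j$ divides $p$, which is not divisible by $2$. \eop \\

For a function $u: Z \to \F_p$ and $\zeta \in Z^*$, put
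\begin{equation}
W_u(\zeta) = \sum_{z \in Z} \omega^{u(z) - \zeta(z)}.
\end{equation}
The function $u$ is {\em bent} if $\vert W_u(\zeta) \vert^2 = \vert Z \vert$ for all $\zeta$. We have
\begin{equation}
\label{auto}
\vert W_u(\zeta) \vert^2 = \sum_{\delta \in Z} \omega^{-\zeta(\delta)} \sum_{z \in Z} \omega^{u(z + \delta) - u(z)}.
\end{equation}
If $u$ is a component of a planar function, the inner sum vanishes for $\delta \ne 0$. So all components of a planar function are bent.

\section{Planar functions of prime square order}
\label{planar}

In this section, $Z$ and $Y$ have dimension $2$ over $\F_p$.

\subsection{The sign of a bent function}

Let $u: Z \to \F_p$ be bent. By Lemma \ref{cyc}(b), we can write
\[
W_u(\zeta) = p\,\varepsilon(\zeta)\,\omega^{u^*(\zeta)}, \qquad \varepsilon(\zeta) = \pm 1, \quad u^*(\zeta) \in \F_p.
\]
Consider an affine line $\ell = \{ z : \eta(z) = a \}$ of $Z$, where $\eta \in Z^*$ is nonzero. The sum $\sum_{\lambda \in \F_p} \omega^{\lambda(a - \eta(z))}$ equals $p$ for $z \in \ell$, and $0$ otherwise. Hence
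\[
\sum_{\lambda \in \F_p} W_u(\zeta + \lambda\eta)\,\omega^{\lambda a} = p \sum_{z \in \ell} \omega^{u(z) - \zeta(z)}.
\]
After division by $p$, we obtain for every $\zeta \in Z^*$:
\begin{equation}
\label{line}
\sum_{\lambda \in \F_p} \varepsilon(\zeta + \lambda\eta)\,\omega^{u^*(\zeta + \lambda\eta) + \lambda a} = \sum_{z \in \ell} \omega^{u(z) - \zeta(z)}.
\end{equation}
Both sides have exactly $p$ terms.

\begin{lemma}
\label{sign}
The function $\varepsilon$ is constant on $Z^*$.
\end{lemma}

{\em Proof}.\quad
Apply Lemma \ref{cyc}(a) to the difference of the two sides of (\ref{line}). The coefficients on the right add up to $p$, so $p$ divides $\sum_\lambda \varepsilon(\zeta + \lambda\eta)$. This is a sum of $p$ signs, so it is odd and has absolute value at most $p$. It therefore equals $\pm p$. So $\varepsilon$ is constant on each affine line of $Z^*$, and hence on $Z^*$. \eop \\

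We call this constant the {\em sign} of $u$.

\subsection{Negative sign}

\begin{proposition}
\label{neg}
A bent function $u: Z \to \F_p$ of sign $-1$ is a polynomial of degree at most $2$.
\end{proposition}

{\em Proof}.\quad
In this case, (\ref{line}) reads
\[
\sum_{z \in \ell} \omega^{u(z) - \zeta(z)} + \sum_{\lambda \in \F_p} \omega^{u^*(\zeta + \lambda\eta) + \lambda a} = 0.
\]
This is a vanishing sum of $2p$ powers of $\omega$, all with coefficient $+1$. By Lemma \ref{cyc}(a), each power occurs exactly twice. So for every line $\ell$ and every $\zeta \in Z^*$, the function $u - \zeta$ takes no value more than twice on $\ell$.

Complete the affine space $Z \times \F_p$ to $\PG(3,p)$, with homogeneous coordinates $(z_0,z_1,z_2,y)$ and plane at infinity $z_0 = 0$. Let $\Gamma$ consist of the graph of $u$ and the point $v = (0,0,0,1)$. A line through $v$ contains at most one other point of $\Gamma$. An affine line not through $v$ is the graph of a function $\zeta + b$, with $b \in \F_p$, restricted to some line $\ell$ of $Z$. By the previous paragraph, it contains at most two points of $\Gamma$. Finally, $v$ is the only point of $\Gamma$ at infinity.

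So $\Gamma$ has $p^2 + 1$ points, no three collinear, and by Theorem \ref{BP} it is an elliptic quadric. The plane $z_0 = 0$ meets $\Gamma$ only in $v$, and hence is the tangent plane at $v$. It follows that $\Gamma$ has an equation $z_0y = F(z_0,z_1,z_2)$, with $F$ a quadratic form. Thus $u(z_1,z_2) = F(1,z_1,z_2)$. \eop \\

Nothing similar holds for sign $+1$: the function $z_1\pi(z_2)$ is bent for every permutation $\pi$ of $\F_p$.

\subsection{Counting signs}

Let $f: Z \to Y$ be planar. Choose generators $\xi_0, \ldots, \xi_p$ for the $p + 1$ one-dimensional subspaces of $Y^*$, and let $\varepsilon_j$ be the sign of the bent function $\xi_jf$.

\begin{lemma}
\label{half}
Exactly $(p + 1)/2$ of the signs $\varepsilon_j$ are equal to $-1$.
\end{lemma}

{\em Proof}.\quad
Write $W_{\xi_jf}(0) = p\,\varepsilon_j\,\omega^{a_j}$. For $\lambda \in \F_p^\times$, the automorphism $\omega \mapsto \omega^\lambda$ gives $W_{\lambda\xi_jf}(0) = p\,\varepsilon_j\,\omega^{\lambda a_j}$. By orthogonality of characters,
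\[
p^2\,\vert f^{-1}(0) \vert = \sum_{\xi \in Y^*} W_{\xi f}(0) = p^2 + p\sum_{j=0}^{p} \varepsilon_j \sum_{\lambda \in \F_p^\times} \omega^{\lambda a_j}.
\]
Each inner sum equals $p - 1$ or $-1$. Dividing by $p$ and reducing modulo $p$, we find that $p$ divides $\sum_j \varepsilon_j$. This sum of $p + 1$ signs is even, and its absolute value is less than $2p$. So it is zero. \eop \\

{\em Proof of Theorem \ref{MT2}}.\quad
Since $(p + 1)/2 \geq 2$, Lemma \ref{half} provides a basis of $Y^*$ for which both corresponding components of $f$ have sign $-1$. By Proposition \ref{neg}, these components have degree at most $2$. So $f$ has the form (\ref{qf}).

Consider the projective plane of binary quadratic forms over $\F_p$. The degenerate forms make up a nonsingular conic, and $\mathbf{GL}_2(p)$ induces the full linear group of this conic. The forms $\xi\beta(z,z)$, with $\xi \ne 0$, are nondegenerate, so they make up an external line. The same holds for the components of the planar function $z^2$ on $\F_{p^2}$. The group of the conic is transitive on external lines. So after a linear substitution, $\frac12\beta(z,z)$ and $z^2$ have the same space of components, and then they differ by a linear bijection of the codomain. \eop

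\section{Slicing a generalized oval}
\label{slice}

In this section and the next, $\mO$ is a generalized oval in a space $V$ of dimension $3n$ over $\F_p$. Here $n$ is arbitrary, $p$ is odd, and $q = p^n$.

\subsection{Coordinates}

Label two elements of $\mO$ as $E_0$ and $E_\infty$, and let $C$ be the set of the $q$ labels different from $\infty$. Put
\[
X = E_0, \qquad Z = T_0 \cap T_\infty, \qquad Y = E_\infty.
\]
Since $T_0 \cap E_\infty = T_\infty \cap E_0 = 0$, we have $\dim Z = n$, and
\[
V = X \oplus Z \oplus Y, \qquad T_0 = X \oplus Z, \qquad T_\infty = Z \oplus Y.
\]
We write vectors as $(x,z,y)$. For $c \in C$, the element $E_c$ is a complement of $T_\infty$, and $T_c$ is a complement of $E_\infty$. So there are linear maps $M_c, N_c, A_c, B_c$ such that
\begin{equation}
E_c = \{ (x, M_cx, N_cx) : x \in X \}, \qquad T_c = \{ (x,z,y) : y = A_cx + B_cz \}.
\end{equation}
All four maps vanish for $c = 0$. The inclusion $E_c \subseteq T_c$ says that
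\begin{equation}
\label{incl}
N_c = A_c + B_cM_c.
\end{equation}

Fix $x \in X$, $x \ne 0$. For $c \ne d$ the sum $E_c + E_d + E_\infty$ is direct, so $M_cx \ne M_dx$. Hence $c \mapsto M_cx$ is a bijection from $C$ to $Z$. We define the {\em slice function} $f_x: Z \to Y$ by
\begin{equation}
f_x(M_cx) = N_cx \qquad (c \in C).
\end{equation}
Its graph is the intersection of the union of the elements of $\mO$ with the coset $x + T_\infty$. For the conic $z^2 = 2xy$, for instance, we have $f_x(z) = z^2/(2x)$.

\subsection{A congruence}

\begin{lemma}
\label{hyp}
Let $\varphi$ be a nonzero linear form on $V$ which vanishes on $E_d$. If $\varphi$ vanishes on $T_d$, then it vanishes on no other element of $\mO$. Otherwise, it vanishes on exactly one other element.
\end{lemma}

{\em Proof}.\quad
In the $2n$-dimensional space $V/E_d$, the images of $T_d$ and of the $q$ other elements are $q + 1$ pairwise complementary subspaces of dimension $n$. The same is then true for their annihilators in the dual space. Since $(q + 1)(q - 1) = q^2 - 1$, each nonzero form lies in exactly one annihilator. \eop \\

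\begin{lemma}
\label{cong}
Let $\xi \in Y^*$ and $x \in X$ be nonzero.
\begin{itemize}
\item[{\rm (a)}] The map $c \mapsto \xi B_c$ is a bijection from $C$ to $Z^*$.
\item[{\rm (b)}] For each $c \in C$, we have $W_{\xi f_x}(\xi B_c) \equiv \omega^{\xi A_cx} \pmod 2$.
\end{itemize}
\end{lemma}

{\em Proof}.\quad
Fix $\zeta \in Z^*$. For $d \in C$, put $\rho_d = \xi N_d - \zeta M_d \in X^*$, and define a form on $V$ by
\[
\varphi_d(x',z,y) = \xi(y) - \zeta(z) - \rho_d(x').
\]
It does not vanish on $E_\infty$. For $d' \in C$, it vanishes on $E_{d'}$ if and only if $\rho_{d'} = \rho_d$.

If $\varphi_d$ vanishes on $T_d$, then evaluation at the vectors $(0,z,B_dz)$ shows that $\zeta = \xi B_d$. Conversely, if $\zeta = \xi B_d$, then $\rho_d = \xi A_d$ by (\ref{incl}), and $\varphi_d$ vanishes on $T_d$.

By Lemma \ref{hyp}, the labels $d$ with $\xi B_d \ne \zeta$ therefore fall into pairs $\{d,d'\}$ with $\rho_d = \rho_{d'}$. As $\vert C \vert = q$ is odd, some label $c$ satisfies $\xi B_c = \zeta$. So the map in (a) is onto. Its domain and codomain both have size $q$, which proves (a).

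In particular, $c$ is the only unpaired label. By the definition of $f_x$, we get
\[
W_{\xi f_x}(\zeta) = \sum_{d \in C} \omega^{\rho_d(x)} \equiv \omega^{\rho_c(x)} = \omega^{\xi A_cx} \pmod 2.
\]
This proves (b). \eop

\subsection{Planarity}

{\em Proof of Theorem \ref{MT3}(i)}.\quad
Fix nonzero vectors $x \in X$ and $\delta \in Z$. For $y \in Y$, let $m(y)$ be the number of $z \in Z$ with $f_x(z + \delta) - f_x(z) = y$. Fourier inversion in (\ref{auto}), followed by summation over $\xi$, gives
\[
q^2\,m(y) = \sum_{\xi \in Y^*} \omega^{-\xi(y)} \sum_{\zeta \in Z^*} \vert W_{\xi f_x}(\zeta) \vert^2\,\omega^{\zeta(\delta)}.
\]
The term $\xi = 0$ contributes $q^2$. For $\xi \ne 0$, Lemma \ref{cong} shows that $\vert W_{\xi f_x}(\zeta) \vert^2 \equiv 1 \pmod 2$ for every $\zeta$. The inner sum is then congruent to $\sum_\zeta \omega^{\zeta(\delta)} = 0$.

Hence $q^2m(y) \equiv q^2 \pmod 2$, and $m(y)$ is odd for each of the $q$ vectors $y$. Since $\sum_y m(y) = q$, we conclude that $m(y) = 1$ for all $y$. \eop \\

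\begin{remark}
{\rm In $\hT(\mO)$, planarity of the slices says that certain triads of points have exactly two centers. So it can also be deduced from the theorem of \cite{BBW} that, in a quadrangle of odd order, all points are antiregular as soon as one of them is. We gave a direct proof since Lemma \ref{cong}(b) is needed again below.}
\end{remark}

\section{Quadratic slices}
\label{quad}

We keep the notation of section \ref{slice}. Assume that $p > n$, and that each $f_x$ is quadratic. Let $\beta_x$ be its symmetric bilinear map, as in (\ref{qf}).

\subsection{Tangent spaces and derivatives}

The tangent space $T_c$ is defined by a purely combinatorial condition. We first show that it is also tangent in the algebraic sense.

\begin{lemma}
\label{tang}
For all $x \ne 0$, $c \in C$ and $w \in Z$, we have
\[
f_x(M_cx + w) = N_cx + B_cw + \tfrac12\beta_x(w,w).
\]
\end{lemma}

{\em Proof}.\quad
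Fix $x$ and $c$, write $\beta = \beta_x$, and put
\[
h(w) = f_x(M_cx + w) - A_cx - B_c(M_cx + w).
\]
By (\ref{incl}), we have $h(0) = 0$. So $h(w) = \frac12\beta(w,w) + Lw$ for a linear map $L: Z \to Y$, and we must prove that $L = 0$. Since $T_c$ meets all other elements of $\mO$ trivially,
\begin{equation}
\label{only}
h(w) \ne 0 \quad \text{for all } w \ne 0.
\end{equation}

Let $\xi \in Y^*$ be nonzero. As $f_x$ is planar, $\xi\beta$ is nondegenerate. So there is a unique $w_\xi \in Z$ with $\xi\beta(w_\xi,\cdot) + \xi L = 0$, and then
\[
\xi h(w_\xi + w) = \xi h(w_\xi) + \tfrac12\xi\beta(w,w).
\]
Pairing $w$ with $-w$, we find that $\sum_w \omega^{\xi h(w)} \equiv \omega^{\xi h(w_\xi)} \pmod 2$. On the other hand, this sum equals $\omega^{-\xi A_cx}\,W_{\xi f_x}(\xi B_c)$, which is congruent to $1$ by Lemma \ref{cong}(b). Now Lemma \ref{cyc}(c) gives
\begin{equation}
\label{crit}
\xi h(w_\xi) = 0.
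\end{equation}

For any $\xi \in Y^*$, define a symmetric bilinear form $\Phi_\xi$ on $Z \oplus \F_p$ by
\[
\Phi_\xi\big((w,a),(w',a')\big) = \xi\big(\beta(w,w') + a'Lw + aLw'\big).
\]
It depends linearly on $\xi$, and $\Phi_\xi((w,1),(w,1)) = 2\xi h(w)$. For $\xi \ne 0$, the vector $(w_\xi,1)$ is orthogonal to $Z$ by the definition of $w_\xi$, and to itself by (\ref{crit}). So it lies in the radical of $\Phi_\xi$, and $\det\Phi_\xi = 0$ for all $\xi \in Y^*$.

We finish with an argument of Flanders \cite{Fl}. Fix $\xi \ne 0$, and let $\xi' \in Y^*$ be arbitrary. The binary form $\det(a\Phi_\xi + b\Phi_{\xi'})$ has degree $n + 1$, and vanishes at all $p + 1 > n + 1$ points of $\PG(1,p)$. So it is the zero polynomial. Compute it in a basis consisting of a basis of $Z$ and the vector $(w_\xi,1)$. In this basis, the last row and column of $\Phi_\xi$ are zero, so the coefficient of $a^nb$ is
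\[
\det(\xi\beta) \cdot 2\xi' h(w_\xi).
\]
Hence $\xi' h(w_\xi) = 0$ for all $\xi'$, that is, $h(w_\xi) = 0$. By (\ref{only}) we have $w_\xi = 0$, which means that $\xi L = 0$. Since $\xi \ne 0$ was arbitrary, $L = 0$. \eop

\subsection{Recovering the field}

{\em Proof of Theorem \ref{MT3}(ii)}.\quad
For $c = 0$, Lemma \ref{tang} says that $f_x(w) = \frac12\beta_x(w,w)$. Substituting this into the same lemma for general $c$, we obtain
\[
B_cw = \beta_x(M_cx,w), \qquad N_cx = \tfrac12\beta_x(M_cx,M_cx).
\]
So $B_cM_dx = \beta_x(M_cx,M_dx)$ is symmetric in $c$ and $d$. This holds for every $x \ne 0$, and therefore
\begin{equation}
\label{comm}
B_cM_d = B_dM_c, \qquad N_c = \tfrac12 B_cM_c \qquad (c, d \in C).
\end{equation}

Choose a label $1 \in C$ different from $0$. The map $M_1$ is bijective, since $M_1x \ne M_0x = 0$ for $x \ne 0$. The map $B_1$ is bijective, since $\xi B_1 \ne \xi B_0 = 0$ for $\xi \ne 0$, by Lemma \ref{cong}(a). Use these two maps to identify $X$, $Z$ and $Y$, so that both become the identity. Taking $d = 1$ in (\ref{comm}) gives $B_c = M_c$. Then (\ref{comm}) says that the maps $M_c$ commute, and that $N_c = \frac12M_c^2$.

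Let $K$ be the commutative $\F_p$-algebra generated by the $M_c$, and let $x \ne 0$. If $k \in K$ and $kx = 0$, then $k$ annihilates every $M_cx$, and so $k = 0$. Thus all nonzero elements of $K$ are injective, and $K$ is a field. Moreover, $k \mapsto kx$ is injective, so $\vert K \vert \leq q$. It follows that $K = \{ M_c : c \in C \}$ has order $q$, and that $X$ is one-dimensional over $K$.

After identifying $X$ with $K$, the elements of $\mO$ are the subspaces
\[
K(0,0,1) \qquad \text{and} \qquad K(1,k,\tfrac12k^2), \quad k \in K.
\]
These are the points of the conic $z^2 = 2xy$ of $\PG(2,q)$. \eop \\

{\em Proof of Theorem \ref{MT1}}.\quad
Let $p$ be odd, and let $\mO$ be a generalized oval of $\PG(5,p)$, so that $n = 2 < p$. Its slice functions are planar by Theorem \ref{MT3}(i), and hence quadratic by Theorem \ref{MT2}. By Theorem \ref{MT3}(ii), $\mO$ is a generalized conic. The statement on TGQs now follows from Theorem \ref{rep}. For $p = 2$, it is known that $\mQ(4,4)$ is the only generalized quadrangle of order $4$ \cite[\S 6.3]{PT}. \eop

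\section{Subquadrangles and subtended ovoids}
\label{sub}

\subsection{One translation point}

The next theorem assumes neither a line of translation points, nor that ovoids are doubly subtended.

\begin{theorem}
\label{subq}
Let $p$ be an odd prime, and let $\mS$ be a generalized quadrangle of order $(p^2,p^4)$ with a translation point $\infty$. Let $\mS'$ be a subquadrangle of order $p^2$ containing $\infty$. Then $\mS' \cong \mQ(4,p^2)$, and every subtended ovoid of $\mS'$ through $\infty$ is an elliptic quadric or a Kantor-Knuth ovoid.
\end{theorem}

{\em Proof}.\quad
Let $L$ be a line of $\mS'$ through $\infty$, and let $\theta$ be a symmetry of $\mS$ about $L$. Each point of $\mS'$ lies on a line of $\mS'$ which meets $L$. That line is fixed by $\theta$, and all its points belong to $\mS'$. So $\theta$ stabilizes $\mS'$, and induces a symmetry of $\mS'$ about $L$. A nontrivial symmetry fixes no point off its axis, so we obtain $p^2$ different symmetries of $\mS'$ in this way. Hence $\infty$ is a translation point of $\mS'$, and $\mS' \cong \mQ(4,p^2)$ by Theorem \ref{MT1}.

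Let $G$ be the group generated by all these symmetries, with $L$ varying. It fixes each line of $\mS$ through $\infty$, and acts regularly on the points of $\mS'$ not collinear with $\infty$. Suppose that the ovoid $\mO_e$ contains $\infty$, so that $e$ is collinear with $\infty$. Let $v, v' \in \mO_e \setminus \{ \infty \}$, and let $g \in G$ map $v$ to $v'$. The point $e$ is the only point of the line $\infty e$ collinear with $v$, and likewise for $v'$. So $g$ fixes $e$, and stabilizes $\mO_e$.

Thus $G_e$ acts regularly on $\mO_e \setminus \{ \infty \}$, and $\mO_e$ is a translation ovoid. Now apply Theorem \ref{trov}. \eop

\subsection{Equivalent structures}

Generalized ovals occur in the literature under several names, and Theorem \ref{MT1} can be read in each of these languages.

\begin{corollary}
Let $p$ be an odd prime.
\begin{itemize}
\item[{\rm (1)}] A set of $p^2 + 1$ lines of the elliptic quadric $\mQ(5,p)$, any three of which span $\PG(5,p)$, is a generalized conic.
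\item[{\rm (2)}] Every elation Laguerre plane of order $p^2$ is Miquelian.
\end{itemize}
\end{corollary}

{\em Proof}.\quad
Statement (1) is a special case of Theorem \ref{MT1}. By \cite{St}, an elation Laguerre plane of order $p^2$ is described by the dual of a generalized oval of $\PG(5,p)$, and generalized conics give the Miquelian plane. This yields (2). \eop \\

Statement (1) answers the question of Shult and Thas \cite{ST,BMS} over all fields of odd prime order.

\section{Beyond prime squares?}

We do not classify TGQs of odd order $p^n$ for $n \geq 3$, and this includes generalized ovals of $\PG(5,q)$ with $q$ not prime. Nor do we classify TGQs of order $(p^2,p^4)$.

Theorem \ref{MT3} is available for larger $n$, but the argument of section \ref{planar} is not. It depends on both sides of (\ref{line}) having exactly $p$ terms, and the analogue of Lemma \ref{sign} already fails in three variables. Indeed, for any map $\nu: \F_p \to \F_p^\times$, the function $\nu(z_3)z_1^2 + z_2z_3$ is bent, and the sign of its character sum at $(\zeta_1,\zeta_2,\zeta_3)$ varies with the quadratic character of $\nu(\zeta_2)$.

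By Theorem \ref{MT3}, however, the Dembowski-Ostrom conjecture for $\F_{p^n}$ with $p > n$ would be enough to show that every TGQ of order $p^n$ is classical.

\end{document}
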